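\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\bmu}{\overline{\mu}}
\newcommand{\av}[1]{\bigl\langle #1\bigr\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
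\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{d}

\title[Equidistribution of random walks via the heat flow]{Effective equidistribution of random walks on simple homogeneous spaces via the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a lattice in a non-compact simple Lie group $G$. B\'enard and He proved that a Zariski-dense random walk on $G/\Lambda$ converges in law to the Haar measure from every point with infinite orbit, and does so exponentially fast from every initial distribution of positive dimension. We give a short proof of these theorems, in the same generality.

The difficult step is to show that the walk increases the dimension of a measure. We deduce it from a single inequality: for $q$ slightly larger than $1$, a random matrix product contracts on average an $L^q$ energy defined by the heat flow. The reason is that this energy is almost concave as a function of the covariance matrix of the heat kernel, as one sees by integrating by parts. No projection theorem, sum-product estimate, Brascamp--Lieb inequality or root system is needed.
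\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Throughout, $G$ is a connected non-compact real Lie group with finite center whose Lie algebra $\kg$ is simple, $\Lambda$ is a lattice in $G$, and $m_X$ is the Haar probability measure on $X=G/\Lambda$. A Euclidean norm on $\kg$ is fixed. It defines a right-invariant Riemannian metric on $G$, hence a metric on $X$.

The walk is driven by a probability measure $\mu$ on $G$, and $\Gamma_\mu$ is the group generated by $\supp\mu$. We make two standing assumptions. The measure $\mu$ has a \emph{finite exponential moment}: $\int\|\Ad g\|^\eps\dd\mu(g)<\infty$ for some $\eps>0$. It is also \emph{Zariski-dense}: $\Ad(\Gamma_\mu)$ is Zariski-dense in $\Ad(G)$. If the walk starts with law $\nu$, its law at time $n$ is $\mu^n*\nu$.

The three theorems below are Theorems 1.1--1.3 of B\'enard and He \cite{BH25}. Our contribution is their proof.

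\medskip\noindent\textbf{Equidistribution in law.}
The first one removes the Ces\`aro average from a theorem of Benoist and Quint \cite{BQ1,BQ3}.

\begin{thm}[Equidistribution in law]\label{thm:law}
If $x\in X$ has infinite $\Gamma_\mu$-orbit, then $\mu^n*\delta_x(f)\to m_X(f)$ for every bounded continuous function $f$ on $X$.
\end{thm}

\noindent\textbf{Effective equidistribution.}
For $\beta\in(0,1]$, put
\[
\|f\|_{C^{0,\beta}}=\|f\|_\infty+\sup_{x\ne y}\frac{|f(x)-f(y)|}{\dist(x,y)^\beta},
\qquad
\cW_\beta(\nu,\nu')=\sup_{\|f\|_{C^{0,\beta}}\le1}|\nu(f)-\nu'(f)|.
\]
Write $\inj(x)$ for the injectivity radius at $x$. The central result is the following.

\begin{thm}[Effective equidistribution I]\label{thm:I}
For all $\beta,\kappa\in(0,1]$ there is $\eps=\eps(X,\mu,\beta,\kappa)>0$ with the following property for all sufficiently small $\delta>0$. If a probability measure $\nu$ on $X$ gives mass at most $\rho^\kappa$ to every ball of radius $\rho\in[\delta,\delta^\eps]$, then
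\[
\cW_\beta(\mu^n*\nu,m_X)\le\delta^\eps+2\nu\{\inj\le\delta^\eps\}\qquad\text{for all } n\ge|\log\delta|.
\]
\end{thm}

\noindent\textbf{Effective equidistribution under arithmetic assumptions.}
Let $x_0\in X$ be the trivial coset, and $W_R$ the set of points whose $\Gamma_\mu$-orbit has at most $R$ elements. Put
\[
h_R(x)=\max\{|\log\dist(x,W_R)|,\ \dist(x,x_0)\},
\]
the first term being omitted when $W_R$ is empty.

\begin{thm}[Effective equidistribution II]\label{thm:II}
Suppose that $\Lambda$ is arithmetic, that $\mu$ has finite support, and that $\Ad(\Gamma_\mu)$ and $\Ad(\Lambda)$ have algebraic entries in a common basis of $\kg$. For every $\beta\in(0,1]$ there is $A>1$ such that $\cW_\beta(\mu^n*\delta_x,m_X)\le R^{-1}$ whenever $x\in X$, $R\ge2$ and $n\ge A\log R+A\,h_{R^A}(x)$.
\end{thm}

\subsection{About the proofs}

We keep the three phases of \cite{BH24,BH25}, a scheme already present in \cite{BFLM}. The walk first acquires a small positive dimension. This dimension is then raised until it is close to $d=\dim G$. Finally, a spectral gap converts high dimension into equidistribution.

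The work of \cite{BH25} lies in the second phase. It uses two multislicing theorems, a subcritical projection theorem drawn from effective Brascamp--Lieb inequalities \cite{BHBL}, a submodular inequality for representations, a study of the transversality of highest weight spaces, and the sum-product machinery behind the projection theorems of Bourgain and He \cite{Bou,He}. We know of no other proof. The later work \cite{BZ} on diffeomorphisms also relies on multislicing. Here, Sections \ref{sec:hessian}--\ref{sec:increment} replace all of these tools.

\medskip\noindent\textbf{An energy with exponent close to one.}
Let $\nu$ be a measure on $\R^d$ and $p_t$ its convolution with the Gaussian density of covariance $tI$. For $\alpha\in(0,d)$ and $\theta\in(0,1]$, consider
\[
\cE(\nu)=\int_0^\infty t^{\theta(d-\alpha)/2}\Bigl(\int_{\R^d}p_t^{1+\theta}\Bigr)\frac{\mathrm dt}{t}.
\]
This is a power of a Besov norm, and a bound on it says that $\nu$ has dimension at least $\alpha$. For $\theta=1$ it is a multiple of the Riesz energy $\iint\|x-y\|^{-\alpha}\dd\nu\dd\nu$, which the linear walk contracts for small $\alpha$, by \cite{EM}. We show that the contraction holds for \emph{every} $\alpha\in(0,d)$ once $\theta$ is small enough (Theorem \ref{thm:contraction}). The dimensional increment on $X$ follows by reading this in exponential charts.

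\medskip\noindent\textbf{Concavity.}
The map $g\mapsto\cE(g\nu)$ is a function on the symmetric space of $\SL_d(\R)$. We compute its Hessian in a direction $A$ (Theorem \ref{thm:hessian}). The term of order $\theta$ is minus an average of $|[A,H]|^2$, where $H=t\nabla^2\log p_t$. So the energy is concave to first order in $\theta$. After a change of basis the walk has no drift, and concavity makes the energy decrease, unless $H$ almost commutes with the steps of the walk. In that case $H$ is almost scalar, by irreducibility. The term of order $\theta^2$ is then close to a negative multiple of $\alpha(d-\alpha)$, and the energy decreases again.

\medskip\noindent\textbf{Related works.}
The computation in Lemma \ref{lem:derivatives} is an $L^q$ version of the classical formula for the second derivative of entropy along the heat flow; see \cite{Vil}, and \cite{PP} for matrix-valued covariances. Heat flow is also a known route to Brascamp--Lieb inequalities \cite{CLL,BCCT}. For symmetric $\mu$, the change of basis in Lemma \ref{lem:centering} is a discrete analogue of Corlette's harmonic metric \cite{Cor}. We have not found Theorems \ref{thm:hessian} and \ref{thm:contraction} in the literature. The remaining arguments follow known lines. Section \ref{sec:reduction} adapts \cite{BH24}, and its final smoothing step also appears in \cite{KK}. Linearizing at a small scale, as in Section \ref{sec:increment}, is an idea of \cite{BH25}, inspired by \cite{Shm}.

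For Theorems \ref{thm:law} and \ref{thm:I} we quote, beyond textbook material, only the three classical estimates of \S\ref{sec:inputs}. For Theorem \ref{thm:II} we also quote the arithmetic closing lemma of \cite{BH24}, as is done in \cite{BH25}. It belongs to the first phase. Our exponent $\theta$ comes from a compactness argument, so we obtain no numerical value for $\eps$.

\subsection{Conventions and notations}

We write $gv=\Ad(g)v$ for $v\in\kg$, and $g\nu$ for the image of a measure $\nu$ under $g$. An element $g$ acts on $X$ as a bi-Lipschitz map with constant
\[
N(g)=\max(\|\Ad g\|,\|\Ad g^{-1}\|).
\]
Open balls are denoted by $B_r(x)$, and by $B^G_r$, $B^\kg_r$ when centered at the origin of $G$ or $\kg$. Thus $\inj(x)$ is the largest $r$ for which $g\mapsto gx$ is injective on $B_r^G$. As $X$ has finite volume, $\inj$ is bounded and the sets $\{\inj\ge r\}$ are relatively compact. From $\inj(gx)\ge\inj(x)/N(g)$ we get $|\log\inj(x)|\ll1+\dist(x,x_0)$.

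For matrices, $A^\T$ is the transpose and $|A|$ the Hilbert--Schmidt norm. In Sections \ref{sec:reduction} and \ref{sec:increment}, the constants in $\ll$ and $O(\cdot)$ may depend on $X$, $\mu$ and the parameters $\beta,\varkappa$. In Sections \ref{sec:hessian} and \ref{sec:contraction} they depend only on $d$ and on the indicated subscripts.

\section{Reduction of the main results and overview}\label{sec:reduction}

We state here the dimensional increment, Proposition \ref{pr:increment}, and deduce the three theorems from it.

\subsection{Classical estimates and the dimensional increment}\label{sec:inputs}

Let $Pf(x)=\int f(gx)\dd\mu(g)$. For every small enough $s\in(0,1)$ there is $c>0$ such that, for all $n\ge0$,
\begin{align}
\int\|gv\|^{-s}\dd\mu^n(g)&\ll e^{-cn}\|v\|^{-s} &&(v\in\kg,\ v\neq0),\tag{E}\label{E}\\
\int\inj(gx)^{-s}\dd\mu^n(g)&\ll e^{-cn}\inj(x)^{-1}+1 &&(x\in X),\tag{R}\label{R}\\
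\|P^nf\|_{L^2}&\ll e^{-cn}\|f\|_{L^2} &&(f\in L^2(X),\ m_X(f)=0).\tag{S}\label{S}
\end{align}
The expansion estimate \eqref{E} is \cite[Lemma 4.2]{EM}. The recurrence estimate \eqref{R} goes back to \cite{EM,BQrec}. In this form, it is obtained by integrating the tail bound $\mu^n*\delta_x\{\inj<r\}\ll r^{c_0}(e^{-c_0n}\inj(x)^{-1}+1)$, valid for some $c_0>0$ by \cite[Lemma 4.8]{BH24}. The spectral gap \eqref{S} follows from \cite[Theorem C]{Sha}, because the closure of $\Gamma_\mu$ is not amenable and $G$ has no almost invariant vectors among functions of mean zero \cite{Bek}.

The image $\check\mu$ of $\mu$ under inversion satisfies the standing assumptions too. We fix $s,c$ that work for both $\mu$ and $\check\mu$, with $\int N^s\dd\mu<\infty$. We then fix $\lambda>0$ such that $(\int N^s\dd\mu)^\lambda\le e^{s/8}$, and attach to each scale $\rho\in(0,1)$ the time
\[
n_\rho=\lfloor\lambda|\log\rho|\rfloor.
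\]
Since $N$ is submultiplicative, Markov's inequality gives
\begin{equation}\label{eq:tail}
\mu^{n_\rho}\{N>\rho^{-1/4}\}\le\rho^{s/8}.
\end{equation}

We measure dimension by a variant of the robustness of \cite{BH24,BH25}.

\begin{definition}
A measure $\nu$ on $X$ is \emph{$(\alpha,\rho,\tau)$-robust} if there is a measure $\nu'\le\nu$ with $(\nu-\nu')(X)\le\tau$ and $\nu'(B_\rho(x))\le\rho^\alpha$ for all $x\in X$.
\end{definition}

\begin{proposition}[Dimensional increment]\label{pr:increment}
For every $\varkappa\in(0,1)$ there is $\eps>0$ such that the following holds for $\alpha\in[\varkappa,d-\varkappa]$ and $\rho\in(0,\eps)$. Let $\nu$ be a measure of mass at most $1$ on $\{\inj\ge\rho^{1/2}\}$, with
\[
\nu(B_r(x))\le r^\alpha\qquad\text{for all }x\in X,\ r\in[\rho^2,\rho^{1/2}]\cap2^{\Z}.
\]
Then $\mu^{n_\rho}*\nu$ is $(\alpha+\eps,\rho,\rho^\eps)$-robust.
\end{proposition}

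The proof is in Section \ref{sec:increment}.

\subsection{Positive dimension}

The next two lemmas start the bootstrap. The first is the usual Margulis inequality for pairs of points. For $x\ne y$ in $X$, put $\omega(x,y)=\min(1,\dist(x,y))^{-s}$.

\begin{lemma}[Repulsion]\label{lem:repulsion}
There is $c'>0$ such that, for all $x\ne y$ and $n\ge0$,
\[
\int\omega(gx,gy)\dd\mu^n(g)\ll e^{-c'n}\bigl(\omega(x,y)+\inj(x)^{-1}\bigr)+1.
\]
\end{lemma}

\begin{proof}
Call the left-hand side $P^n\omega(x,y)$, and let $r_0>0$ be a small constant. If $\dist(gx,gy)<r_0$, then $y=\exp(v)x$ for some $v$ with $\|gv\|\le2\dist(gx,gy)$. The equation $y=\exp(v)x$ has at most one solution $v_0$ of norm less than $\min(r_0,\inj(x))$, and $\|v_0\|\ge\dist(x,y)$. Every other solution satisfies $\|gv\|\gg\inj(x)/N(g)$. So for all $g$,
\[
\omega(gx,gy)\ll\|gv_0\|^{-s}+N(g)^s\inj(x)^{-s},
\]
without the first term if $v_0$ does not exist. By \eqref{E}, we get $P^k\omega\le Ce^{-ck}\omega+C_k\inj^{-s}$ for all $k\ge0$, where $\inj$ is evaluated at the first point. Fix $k\geq1$ with $Ce^{-ck}\le1/2$. For $n=jk+i$ with $0\le i<k$, iteration gives
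\[
P^n\omega\le2^{-j}P^i\omega+C_k\sum_{l=0}^{j-1}2^{-l}P^{n-(l+1)k}(\inj^{-s}),
\]
and \eqref{R} finishes the proof.
\end{proof}

The second lemma serves only for Theorem \ref{thm:law}.

\begin{lemma}[Decay of atoms]\label{lem:atoms}
If $\Gamma_\mu x$ is infinite, then $\sup_y\mu^n*\delta_x(\{y\})\to0$.
\end{lemma}

\begin{proof}
Put $a_n(y)=\mu^n*\delta_x(\{y\})$. Then $a_{n+1}=Ta_n$, where $T\varphi(y)=\int\varphi(g^{-1}y)\dd\mu(g)$ has norm at most $1$ on $\ell^\infty(X)$ and on $\ell^2(X)$. If the conclusion fails, there are thus $M>0$ and points $y_n$ with $a_n(y_n)\ge M$ for all $n$.

We first show that the set $\{y_n\}$ is finite. By \eqref{R}, some set $K=\{\inj\ge r\}$, with $r<1$, has $\mu^n*\delta_x(K)\ge1-M/2$ for all $n$. It contains every $y_n$. Fix a large integer $k$. For $n\ge k$, conditioning on the position at time $n-k$ gives $z_n\in K$ such that the event $\{g:gz_n=y_n\}$ has $\mu^k$-measure at least $M/2$. Among infinitely many such events, two intersect in measure at least $M^2/8$, by Cauchy--Schwarz. If $\{y_n\}$ were infinite, it would accumulate, and we would find distinct, arbitrarily close $y,y'\in K$ and distinct $z,z'\in K$ with
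\[
\mu^k\{g:gz=y,\ gz'=y'\}\ge M^2/8.
\]
Apply Lemma \ref{lem:repulsion} to $\mu$ at $(z,z')$ and to $\check\mu$ at $(y,y')$. The sum $\Omega=\omega(y,y')+\omega(z,z')$ then satisfies $M^2\Omega\ll e^{-c'k}\Omega+r^{-1}$. For $k$ large in terms of $M$, this bounds $\Omega$, a contradiction.

By the mean ergodic theorem, the Ces\`aro averages of $(a_n)$ converge in $\ell^2(X)$ to the orthogonal projection $\varphi$ of $a_0$ on the space of $T$-fixed vectors. Since $\{y_n\}$ is finite, $\varphi\ne0$, so $\varphi(x)=\|\varphi\|^2>0$. The equality $\langle T\varphi,\varphi\rangle=\|\varphi\|^2$ forces $\varphi\circ g^{-1}=\varphi$ for $\mu$-almost every $g$. The stabilizer of the finite set $\{\varphi=\varphi(x)\}$ is closed and has full measure, so it contains $\Gamma_\mu$. Hence $\Gamma_\mu x$ is finite.
\end{proof}

\subsection{Proof of the main results}

All three theorems follow from one estimate.

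\begin{proposition}\label{pr:master}
For every $\beta\in(0,1]$ there are $C>1$ and $\xi\in(0,1)$ with the following property. Let $0<r\le\eta\le1/2$, and let $\nu$ be a probability measure on $X$ giving mass at most $\eta$ to every ball of radius $r$. Then
\[
\cW_\beta(\mu^n*\nu,m_X)\le C\eta^\xi+2\nu\{\inj<r\}\qquad\text{for all }n\ge C|\log r|.
\]
\end{proposition}

\begin{proof}
Replace $\nu$ by its restriction to $\{\inj\ge r\}$, and put $\nu_n=\mu^n*\nu$. It suffices to show $|\nu_n(f)|\ll\eta^\xi$ when $m_X(f)=0$ and $\|f\|_{C^{0,\beta}}\le2$.

\emph{Phase I.} Let $n\ge m_0=C_0|\log r|$, with $C_0$ a large constant. By \eqref{R},
\begin{equation}\label{eq:cusp}
\nu_n\{\inj<\rho\}\ll\rho^s\qquad(\rho>0).
\end{equation}
The pairs at distance less than $r$ have $\nu\otimes\nu$-measure at most $\eta$. For the other pairs, the bound in Lemma \ref{lem:repulsion} is $O(1)$. Hence, for $\rho\in[\eta,1)$,
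\[
\iint g\nu(B_{2\rho}(y))\dd(g\nu)(y)\dd\mu^n(g)\ll\eta+\rho^s\ll\rho^s.
\]
Restrict each $g\nu$ to $\{y:g\nu(B_{2\rho}(y))\le\rho^{s/2}\}$ and average over $g$. By Markov's inequality, this shows that $\nu_n$ is $(s/2,\rho,O(\rho^{s/2}))$-robust.

\emph{Phase II.} Let $\varkappa=\min(s,c\lambda)/2$ and take $\eps$ from Proposition \ref{pr:increment}. Put $\alpha_j=\varkappa+j\eps$ and $m_j=m_0+j\lambda|\log\eta|$. Let $J$ be the first index with $\alpha_J>d-\varkappa$. We claim that for each $j\le J$ there is a constant $\xi_j>0$ such that
\begin{equation}\label{eq:induction}
\nu_n\text{ is }(\alpha_j,\rho,O(\rho^{\xi_j}))\text{-robust for all }n\ge m_j,\ \rho\in[\eta^{2^{-j}},1).
\end{equation}
Phase I gives the case $j=0$. Assume \eqref{eq:induction} for some $j<J$, and let $n\ge m_{j+1}$ and $\rho\ge\eta^{2^{-j-1}}$. We may suppose $\rho<\eps$, the claim being trivial otherwise. As $n-n_\rho\ge m_j$, we can apply \eqref{eq:induction} to $\nu_{n-n_\rho}$ at each dyadic scale in $[\rho^2,\rho^{1/2}]$. Take the minimum of the resulting submeasures and restrict it to $\{\inj\ge\rho^{1/2}\}$. By \eqref{eq:cusp}, the total mass removed is $O(|\log\rho|\rho^{\xi_j/2}+\rho^{s/2})$. Proposition \ref{pr:increment} applies to what remains, and gives \eqref{eq:induction} for $j+1$.

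\emph{Phase III.} Let $\rho=\eta^{2^{-J}}$ and $n\ge m_{J+1}$. Note that $m_{J+1}\ll|\log r|$. After removing from $\nu_{n-n_\rho}$ a mass $O(\rho^{\xi_J}+\rho^s)$, we are left with a measure $\nu'$ on $\{\inj\ge\rho\}$ that gives mass at most $\rho^{d-\varkappa}$ to every ball of radius $\rho$. Let $\chi$ be the normalized Haar measure on $B^G_\rho$. Then $\chi*\nu'$ has density $O(\rho^{-\varkappa})$, so by \eqref{S},
\[
|\chi*\nu'(P^{n_\rho}f)|\ll\rho^{-\varkappa}e^{-cn_\rho}\ll\rho^{c\lambda/2}.
\]
By \eqref{eq:tail}, the function $P^{n_\rho}f$ varies by $O(\rho^{3\beta/4}+\rho^{s/8})$ on each ball of radius $\rho$. Therefore $\nu'(P^{n_\rho}f)$, and hence $\nu_n(f)$, is $O(\eta^\xi)$ for some constant $\xi>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
Take $\eps=\kappa\xi/(2C)$, and apply Proposition \ref{pr:master} with $r=\delta^{1/C}\in[\delta,\delta^\eps]$ and $\eta=r^\kappa$.
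\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $\eta\in(0,1/2)$. By Lemma \ref{lem:atoms}, for some $k$ all atoms of $\nu=\mu^k*\delta_x$ have mass less than $\eta$. By tightness, for small $r$, the set $\{\inj<r\}$ and every ball of radius $r$ have $\nu$-measure at most $\eta$. Proposition \ref{pr:master} gives $\limsup_n\cW_1(\mu^n*\delta_x,m_X)\le C\eta^\xi+2\eta$. Let $\eta\to0$, and recall that $\cW_1$ metrizes weak convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}]
Under the arithmetic assumptions, \cite[Theorem 3.3]{BH24} provides $A_0>1$ and $\kappa\in(0,1)$ such that, for all $x\in X$ and all small $r>0$,
\[
\sup_y\mu^k*\delta_x(B_r(y))\le r^\kappa\qquad\text{whenever }k\ge A_0|\log r|+A_0\,h_{r^{-A_0}}(x).
\]
(It is stated for linear groups, a case to which one reduces through the finite cover $X\to\Ad(G)/\Ad(\Lambda)$.) Take $r=R^{-B}$, and choose such a $k\ll|\log r|+h_{r^{-A_0}}(x)$ that also satisfies $e^{-ck}\le\inj(x)$. By \eqref{R}, the measure $\nu=\mu^k*\delta_x$ has $\nu\{\inj<r\}\ll r^s$. Proposition \ref{pr:master} with $\eta=r^\kappa$ then gives $\cW_\beta(\mu^n*\delta_x,m_X)\ll r^{\kappa\xi}+r^s$ for $n\ge k+C|\log r|$. If $B$ is a large constant, this distance is at most $R^{-1}$. Since the sets $W_R$ increase with $R$, we have $h_{r^{-A_0}}(x)\ll1+h_{R^A}(x)$ for $A\ge A_0B$. The theorem follows for $A$ large.
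\end{proof}

\subsection{Overview of the paper}

Only Proposition \ref{pr:increment} is left to prove. Section \ref{sec:hessian} computes the Hessian of the energy. Section \ref{sec:contraction} deduces that linear random walks contract the energy. Section \ref{sec:increment} transfers this contraction to $X$.

\section{The Hessian of the energy}\label{sec:hessian}

This section is a computation in $\R^d$, $d\ge2$, and involves no random walk.

Let $\cM$ be the set of non-zero positive measures on $\R^d$ with bounded, compactly supported density. Fix $\theta\in(0,1]$ and $\alpha\in(0,d)$, and put
\[
q=1+\theta,\qquad b=d-\alpha,\qquad a=\theta b/2.
\]
For a positive definite symmetric matrix $\Sigma$, let $\gamma_\Sigma$ be the centered Gaussian density with covariance $\Sigma$. For $\nu\in\cM$, define
\[
\Phi_\nu(\Sigma)=\int_{\R^d}(\nu*\gamma_\Sigma)^q,\qquad
E_\nu(\Sigma)=\int_0^\infty\Phi_\nu(t\Sigma)\,t^a\frac{\mathrm dt}{t},\qquad
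\cE(\nu)=E_\nu(I).
\]
The integral in $t$ converges, because $\Phi_\nu(t\Sigma)\ll_{\nu,\Sigma}\min(1,t^{-\theta d/2})$ and $0<b<d$. A change of variables gives
\begin{equation}\label{eq:equivariance}
\Phi_\nu(h\Sigma h^\T)=|\det h|^{-\theta}\,\Phi_{h^{-1}\nu}(\Sigma)\qquad(h\in\GL_d(\R)),
\end{equation}
and the same holds for $E_\nu$.

With $p_t=\nu*\gamma_{tI}$, the energy defines an average on functions of $(t,x)$:
\[
\av{F}=\frac1{\cE(\nu)}\int_0^\infty\!\!\int_{\R^d}F(t,x)\,p_t(x)^q\dd x\;t^a\frac{\mathrm dt}{t}.
\]
Let $H=t\nabla^2\log p_t$, and let $H_0$ be its traceless part. We call
\[
\sigma(\nu)=\av{|H_0|^2}^{1/2}
\]
the \emph{anisotropy} of $\nu$.

\begin{thm}[Hessian of the energy]\label{thm:hessian}
The function $E_\nu$ is smooth. We have $\sigma(\nu)\ll1$, and $\|D^jE_\nu(I)\|\ll_j\theta\,\cE(\nu)$ for all $j\ge1$. If $A$ is symmetric and traceless, then $\psi(r)=E_\nu(e^{rA})/\cE(\nu)$ satisfies
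\begin{align}
|\psi'(0)|&\le\theta\,\sigma(\nu)|A|,\label{eq:first}\\
\psi''(0)&=-\frac\theta4\av{|[A,H]|^2}-\frac{\theta^2}4|A|^2\Bigl(\frac{\alpha(d-\alpha)}d+O(\sigma(\nu)+\theta)\Bigr).\label{eq:second}
\end{align}
The implied constants do not depend on $\nu$, $\theta$ or $\alpha$.
\end{thm}

\subsection{Derivatives at a single scale}

Write $p=\nu*\gamma_\Sigma$ and $f=\log p$. For a multi-index $\iota$, we have $\partial^\iota\gamma_\Sigma=\pi_\iota\gamma_\Sigma$ with $\pi_\iota$ a polynomial. Thus
\begin{equation}\label{eq:ratio}
\frac{\partial^\iota p(x)}{p(x)}=\int\pi_\iota(x-y)\,\frac{\gamma_\Sigma(x-y)}{p(x)}\dd\nu(y)
\end{equation}
is an average of $\pi_\iota(x-y)$ over $y\in\supp\nu$. These ratios therefore grow at most polynomially, while $p$ has Gaussian decay, locally uniformly in $\Sigma$. This justifies all differentiations under $\int_{\R^d}$ and all integrations by parts below.

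\begin{lemma}\label{lem:moments}
Let $\Sigma=I$. If $F$ is a fixed polynomial in the ratios $\partial^\iota p/p$, then $\int|F|\,p^q\ll_F\int p^q$, uniformly in $\nu$ and $\theta$.
\end{lemma}

\begin{proof}
It suffices to treat $F=(\partial^\iota p/p)^m$. Jensen's inequality in \eqref{eq:ratio} and the bound $|\pi_\iota|^m\gamma_I\ll_{\iota,m}\gamma_{2I}$ give $|F|\,p\ll_F\nu*\gamma_{2I}=p*\gamma_I$. By the inequalities of H\"older and Young, $\int p^\theta\,(p*\gamma_I)\le\|p\|_q^\theta\,\|p*\gamma_I\|_q\le\|p\|_q^q$.
\end{proof}

For a symmetric matrix $A$, let $D_A$ be the derivative with respect to $\Sigma$ in the direction $A$, and let $\Delta_A=\sum_{i,j}A_{ij}\partial_i\partial_j$.

\begin{lemma}\label{lem:derivatives}
For symmetric $A,B$, we have $D_A\Phi_\nu=\frac\theta2\int p^q\Delta_Af$ and
\[
D_BD_A\Phi_\nu=\int p^q\Bigl(\frac\theta2\tr(A\,\nabla^2f\,B\,\nabla^2f)+\frac{\theta^2}4\Delta_Af\,\Delta_Bf+\frac{\theta^2}{4q}\Delta_A\Delta_Bf\Bigr).
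\]
\end{lemma}

\begin{proof}
The heat equation $D_Bp=\frac12\Delta_Bp$ reads $D_Bf=\frac12(\Delta_Bf+B\nabla f\cdot\nabla f)$. We also have
\begin{equation}\label{eq:laplacian}
\Delta_B(p^q)=q\,p^q(\Delta_Bf+q\,B\nabla f\cdot\nabla f).
\end{equation}
Together these give
\[
D_B(p^q)=\frac1{2q}\Delta_B(p^q)+\frac\theta2p^q\Delta_Bf.
\]
Integrating, we get the first formula. Differentiating that formula,
\[
\frac2\theta D_BD_A\Phi_\nu=\int p^q\Bigl(\frac1{2q}\Delta_A\Delta_Bf+\frac\theta2\Delta_Af\,\Delta_Bf\Bigr)+\int p^q\Delta_AD_Bf.
\]
Here
\[
\Delta_AD_Bf=\frac12\Delta_A\Delta_Bf+\tr(A\,\nabla^2f\,B\,\nabla^2f)+B\nabla f\cdot\nabla\Delta_Af.
\]
Since $p^q\nabla f=\frac1q\nabla(p^q)$, the last term contributes $-\frac1q\int p^q\Delta_A\Delta_Bf$. The coefficients of $\Delta_A\Delta_Bf$ add up to $\frac1{2q}+\frac12-\frac1q=\frac\theta{2q}$.
\end{proof}

\subsection{Proof of the Hessian formula}

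Integration over scales makes $E_\nu$ homogeneous. The commutator comes from the resulting Euler relation.

\begin{proof}[Proof of Theorem \ref{thm:hessian}]
By the first formula of Lemma \ref{lem:derivatives} and the heat equation, each partial derivative of $\Phi_\nu$ of order $j\ge1$ has the form $\theta\int Fp^q$. Here $F$ is a polynomial in the ratios \eqref{eq:ratio}, with degree, orders and coefficients bounded in terms of $j$ and $d$. Lemma \ref{lem:moments} gives $\|D^j\Phi_\nu(I)\|\ll_j\theta\Phi_\nu(I)$ for every $\nu$. By \eqref{eq:equivariance}, the $j$-th derivative of $\Sigma\mapsto\Phi_\nu(t\Sigma)$ is then $O_j(\theta\Phi_\nu(t\Sigma))$, uniformly in $t$ and locally uniformly in $\Sigma$. Moreover $\Phi_\nu$ is non-increasing in $\Sigma$, by Young's inequality. We may thus differentiate under the integral in $t$. This proves that $E=E_\nu$ is smooth and bounds its derivatives.

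Put $v=\sqrt t\,\nabla\log p_t$. Lemma \ref{lem:moments}, applied to the dilates of $\nu$, gives
\begin{equation}\label{eq:moments}
\av{|H|^2+\|v\|^4}\ll1.
\end{equation}
In particular $\sigma=\sigma(\nu)\ll1$.

Multiply $\nu$ by a constant so that $\cE(\nu)=1$. By Lemma \ref{lem:derivatives}, the derivatives of $E$ at $I$ are
\begin{align}
D_AE&=\frac\theta2\av{\tr AH},\label{eq:DE}\\
D_BD_AE&=\frac\theta2\av{\tr AHBH}+\frac{\theta^2}4\av{\tr(AH)\tr(BH)}+\frac{\theta^2}4Q(A,B),\label{eq:DDE}
\end{align}
where $Q(A,B)=q^{-1}\av{t^2\Delta_A\Delta_B\log p_t}$ is a symmetric bilinear form. If $A$ is traceless, then $\tr AH=\tr AH_0$, and \eqref{eq:first} follows.

\emph{The form $Q$ is $O(\sigma)$.} Integrating by parts twice and using \eqref{eq:laplacian},
\[
Q(A,B)=\av{\tr(AH)\,(\tr(BH)+q\,Bv\cdot v)}.
\]
By Cauchy--Schwarz and \eqref{eq:moments}, we get
\begin{equation}\label{eq:Q}
|Q(A,B)|\ll\sigma|A||B|
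\end{equation}
whenever $A$ is traceless. Let $(A_i)$ be an orthonormal basis of the traceless symmetric matrices. For $w\in\R^d$, Parseval's identity for $ww^\T$ reads $\sum_i(A_iw\cdot w)^2=(1-\frac1d)\|w\|^4$. In other words $\sum_i\Delta_{A_i}^2=(1-\frac1d)\Delta_I^2$. Hence $(1-\frac1d)Q(I,I)=\sum_iQ(A_i,A_i)=O(\sigma)$. As $d\ge2$, it follows that \eqref{eq:Q} holds for all symmetric $A,B$.

\emph{Homogeneity.} We have $E(t\Sigma)=t^{-a}E(\Sigma)$ for $t>0$. So at $I$,
\begin{equation}\label{eq:euler}
D_IE=-a,\qquad D_BD_IE=-(a+1)D_BE.
\end{equation}
Comparing with \eqref{eq:DE} and \eqref{eq:DDE} for $A=B=I$, we find
\begin{equation}\label{eq:traces}
\av{\tr H}=-b,\qquad\av{|H|^2}=b+O(\theta).
\end{equation}

\emph{Conclusion.} Let $A$ be traceless. By the chain rule and \eqref{eq:euler} with $B=A^2$,
\[
\psi''(0)=D_AD_AE+D_{A^2}E=D_AD_AE-D_{A^2}D_IE-aD_{A^2}E.
\]
Insert \eqref{eq:DE}, \eqref{eq:DDE} and \eqref{eq:Q}. Since $\tr AHAH-\tr HA^2H=-\frac12|[A,H]|^2$ and $\av{(\tr AH)^2}\le\sigma^2|A|^2$, we obtain
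\[
\psi''(0)=-\frac\theta4\av{|[A,H]|^2}-\frac{\theta^2}4\av{(\tr H+b)\tr(A^2H)}+O(\theta^2\sigma|A|^2).
\]
Write $H=\ell I+H_0$. By \eqref{eq:traces}, $\av{\ell}=-b/d$ and $d\av{\ell^2}=b+O(\sigma+\theta)$. Therefore
\[
\av{(\tr H+b)\tr(A^2H)}=|A|^2\bigl(\av{d\ell^2+b\ell}+O(\sigma)\bigr)=|A|^2\Bigl(b-\frac{b^2}d+O(\sigma+\theta)\Bigr).
\]
Finally $b-b^2/d=\alpha(d-\alpha)/d$, which gives \eqref{eq:second}.
\end{proof}

For $g\in\SL_d(\R)$, let $A_g=-\log(g^\T g)$, a traceless symmetric matrix. By \eqref{eq:equivariance} we have $\cE(g\nu)=E_\nu(e^{A_g})$. Applying \eqref{eq:first} to the measures $e^{-rA/2}\nu$ and integrating over $r\in[0,1]$, we also get
\begin{equation}\label{eq:lipschitz}
|\log E_\nu(e^A)-\log\cE(\nu)|\ll\theta|A|\qquad(A\text{ symmetric and traceless}).
\end{equation}

\section{Linear random walks contract the energy}\label{sec:contraction}

We keep the notations of Section \ref{sec:hessian}. In this section, $L$ is a closed subgroup of $\SL_d(\R)$ that acts irreducibly on $\R^d$ and is generated by unipotent one-parameter subgroups. We let $\mu$ be a probability measure on $L$ with a finite exponential moment, whose support generates a Zariski-dense subgroup of $L$.

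\begin{thm}[Contraction of the energy]\label{thm:contraction}
For every $\varkappa\in(0,1)$ there are $\theta\in(0,1]$ and $C>1$ such that, for all $\alpha\in[\varkappa,d-\varkappa]$, $\nu\in\cM$ and $n\ge0$,
\[
\int\cE(g\nu)\dd\mu^n(g)\le Ce^{-\theta^3n/2}\,\cE(\nu).
\]
\end{thm}

We work with $\bmu=\sum_{n\ge1}2^{-n}\mu^n$. By submultiplicativity of norms, $\int e^{\eps|A_g|}\dd\bmu(g)$ is finite for small $\eps>0$. The support $S$ of $\bmu$ is Zariski-dense in $L$, because the Zariski closure of a semigroup of invertible matrices is a group.

Let $Y$ be the space of positive definite symmetric matrices of determinant $1$, with the isometric action $g\cdot y=gyg^\T$ of $\SL_d(\R)$. It is a complete, simply connected manifold of non-positive curvature \cite[Chapter II.10]{BrH}. The geodesics through $y$ are the curves $r\mapsto y^{1/2}e^{rA}y^{1/2}$, with $A$ symmetric and traceless, and they have speed $|A|$. Put
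\[
y_g=g^{-1}\cdot I=e^{A_g}.
\]
The geodesic from $y$ to $y_g$ corresponds to $A=A_{gh}$, where $h=y^{1/2}$.

\subsection{Two consequences of irreducibility}

The first lemma removes the drift of the walk.

\begin{lemma}[Centering]\label{lem:centering}
There is $h\in\SL_d(\R)$ such that $\int A_{h^{-1}gh}\dd\bmu(g)=0$.
\end{lemma}

\begin{proof}
Let $\log_y:Y\to T_yY$ be the inverse of the Riemannian exponential. It suffices to find a zero $y=h\cdot I$ of the continuous vector field
\[
Z(y)=\int\log_y(g^{-1}\cdot y)\dd\bmu(g).
\]
The function $F(y)=\int\dist(y,g^{-1}\cdot y)\dd\bmu(g)$ is continuous and convex. Suppose that $\{F\le F(I)+1\}$ is unbounded. It then contains a ray $(e^{rA})_{r\ge0}$ with $A\neq0$. By Fatou's lemma, for $\bmu$-almost every $g$, the matrix $e^{-rA/2}g^{-1}e^{rA/2}$ stays bounded along a sequence $r\to\infty$. Such a $g$ preserves the top eigenspace of $A$, which contradicts irreducibility. So this set is bounded. By convexity there is $c>0$ such that $F(y)\ge cR$ whenever $R=\dist(y,I)$ is large.

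In non-positive curvature, the law of cosines gives
\[
2\,\log_y(y')\cdot\log_y(I)\ge\dist(y,y')^2+R^2-\dist(y',I)^2.
\]
For $y'=g^{-1}\cdot y$ we have $\dist(y',I)\le R+|A_g|$. Integrating over $g$,
\[
2\,Z(y)\cdot\log_y(I)\ge c^2R^2-O_\mu(R)>0
\]
for large $R$. Thus $Z$ points inward along a large sphere around $I$. By Brouwer's theorem it vanishes inside.
\end{proof}

\begin{lemma}[Commutators control the anisotropy]\label{lem:commutators}
For every $h\in\SL_d(\R)$ there are $g_1,\dots,g_m\in S$ such that every symmetric matrix $H$, with traceless part $H_0$, satisfies
\[
|H_0|^2\ll_{\mu,h}\sum_i|[A_{g_ih},H]|^2.
\]
\end{lemma}

\begin{proof}
By finite-dimensionality, it suffices to show that a symmetric $H$ commuting with $A_{gh}$ for all $g\in S$ is scalar. Such an $H$ commutes with $(gh)^\T(gh)$. Equivalently, $gH'g^{-1}$ is symmetric, where $H'=hHh^{-1}$. By Zariski-density, this holds for all $g\in L$. The norm of a symmetric matrix is determined by its eigenvalues, so the orbit of $H'$ under conjugation by $L$ is bounded. A bounded polynomial is constant, so $H'$ commutes with every unipotent one-parameter subgroup of $L$, hence with $L$. The eigenspaces of $H'$ are then $L$-invariant. Since $H'$ is diagonalizable over $\R$, it is scalar.
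\end{proof}

\subsection{Proof of the contraction}

\begin{proposition}\label{pr:onestep}
Assume $\int A_g\dd\bmu(g)=0$. If $\theta$ is small enough in terms of $\mu$ and $\varkappa$, then for all $\alpha\in[\varkappa,d-\varkappa]$ and $\nu\in\cM$,
\[
\int\cE(g\nu)\dd\bmu(g)\le(1-\theta^3)\,\cE(\nu).
\]
\end{proposition}

\begin{proof}
Suppose the inequality fails for a sequence $(\theta_k,\alpha_k,\nu_k)$ with $\theta_k\to0$. Let $E_k$ be the function $E_{\nu_k}$ with parameters $\theta_k,\alpha_k$, normalized by $E_k(I)=1$. The functions $u_k=(E_k-1)/\theta_k$ on $Y$ then satisfy
\begin{equation}\label{eq:failure}
\int u_k(y_g)\dd\bmu(g)>-\theta_k^2.
\end{equation}
For $y\in Y$ and $h=y^{1/2}$, let $\av{\cdot}_{k,y}$ and $\sigma_k(y)$ be the average and the anisotropy attached to $h^{-1}\nu_k$. By \eqref{eq:equivariance} and \eqref{eq:second},
\begin{multline}\label{eq:uk}
\frac{\mathrm d^2}{\mathrm dr^2}\Big|_{r=0}u_k(he^{rA}h)=-\frac{E_k(y)}4\av{|[A,H]|^2}_{k,y}\\
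-\frac{\theta_kE_k(y)}4|A|^2\Bigl(\frac{\alpha_k(d-\alpha_k)}d+O(\sigma_k(y)+\theta_k)\Bigr).
\end{multline}

\emph{Step 1: a concave limit.} By \eqref{eq:lipschitz}, $E_k\to1$ locally uniformly on $Y$. By Theorem \ref{thm:hessian} and \eqref{eq:equivariance}, the sequence $(u_k)$ is bounded in $C^3$ on compact sets. After extraction, it converges in $C^2$ on compact sets to a function $u$ with $u(I)=0$. Recall that $\sigma_k\ll1$. So \eqref{eq:uk} gives
\[
\frac{\mathrm d^2}{\mathrm dr^2}\Big|_{r=0}u(he^{rA}h)=-\frac14\lim_k\av{|[A,H]|^2}_{k,y}.
\]
Hence $u$ is concave along geodesics. Moreover, by Lemma \ref{lem:commutators}, for every $y\in Y$:
\begin{equation}\label{eq:criterion}
\text{if $u$ is affine on $[y,y_g]$ for all $g\in S$, then $\sigma_k(y)\to0$.}
\end{equation}

\emph{Step 2: the anisotropy tends to zero along the steps of the walk.} By \eqref{eq:lipschitz}, we have $|u_k(y_g)|\ll|A_g|e^{O(\theta_k|A_g|)}$. Dominated convergence in \eqref{eq:failure} gives $\int u(y_g)\dd\bmu(g)\ge0$. On the other hand, concavity gives $u(y_g)\le Du_I(A_g)$, and the right-hand side has integral zero. So equality holds for almost every $g$, and by continuity for all $g\in S$. This means that $u$ is affine on each segment $[I,y_g]$, $g\in S$.

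By \eqref{eq:criterion}, $\sigma_k(I)\to0$. Then \eqref{eq:first} gives $Du_I=0$. Thus $u\le0$ on $Y$, and $\{u=0\}$ is a convex set containing $I$ and all $y_g$, $g\in S$. Now \eqref{eq:criterion} applies at every point of this convex set. In particular,
\begin{equation}\label{eq:isotropic}
\sigma_k(e^{rA_g})\to0\qquad\text{for all }g\in S,\ r\in[0,1].
\end{equation}

\emph{Step 3: the next order.} Apply Taylor's formula to $r\mapsto u_k(e^{rA_g})$ and integrate over $g$. The linear term vanishes, by the centering assumption. In the remainder we use \eqref{eq:uk} at $y=e^{rA_g}$, and drop the commutator term, which is non-positive. This gives
\begin{multline*}
\frac1{\theta_k}\int u_k(y_g)\dd\bmu(g)\\
\le-\frac14\int\!\!\int_0^1(1-r)E_k(e^{rA_g})|A_g|^2\Bigl(\frac{\varkappa^2}d+O(\sigma_k(e^{rA_g})+\theta_k)\Bigr)\dd r\dd\bmu(g).
\end{multline*}
By \eqref{eq:lipschitz}, \eqref{eq:isotropic} and dominated convergence, the right-hand side tends to
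\[
-\frac{\varkappa^2}{8d}\int|A_g|^2\dd\bmu(g).
\]
This number is negative, since $A_g$ does not vanish identically on $S$, by Lemma \ref{lem:commutators}. But the left-hand side exceeds $-\theta_k$, by \eqref{eq:failure}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contraction}]
By \eqref{eq:lipschitz}, a fixed $h\in\SL_d(\R)$ changes all energies by a bounded factor. We may therefore conjugate $L$ and $\mu$ as in Lemma \ref{lem:centering}, and assume $\int A_g\dd\bmu(g)=0$. Take $\theta$ from Proposition \ref{pr:onestep}, and put
\[
\cE'(\nu)=\sum_{n\ge0}2^{-n}\int\cE(g\nu)\dd\mu^n(g)=\cE(\nu)+\int\cE(g\nu)\dd\bmu(g).
\]
Then $\cE\le\cE'\le(2-\theta^3)\cE$, and so
\[
\int\cE'(g\nu)\dd\mu(g)=2\cE'(\nu)-2\cE(\nu)\le\cE'(\nu)-\theta^3\cE(\nu)\le(1-\theta^3/2)\,\cE'(\nu).
\]
The theorem follows by iteration.
\end{proof}

\section{Random walks increase dimension}\label{sec:increment}

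We return to $X=G/\Lambda$ and prove Proposition \ref{pr:increment}. Identify $\kg$ with $\R^d$. Since $\kg$ is simple and $G$ is connected and non-compact, the group $L=\Ad(G)$ acts irreducibly and is generated by unipotent one-parameter subgroups. Fix $\varkappa\in(0,1)$, and let $\theta$ be given by Theorem \ref{thm:contraction} for the image of $\mu$ in $L$. Below, $\alpha\in[\varkappa,d-\varkappa]$ and $\rho>0$ is small.

\subsection{The increment in the Lie algebra}

We first restate the contraction in terms of masses of balls.

\begin{lemma}\label{lem:linear}
Let $K\ge1$. Let $\zeta$ be a compactly supported measure on $\kg$ of mass at most $1$, with $\zeta(B_r(v))\le Kr^\alpha$ for all $v\in\kg$ and $r\ge\rho^2$. Then for all $n\ge0$,
\[
\int_{\{N\le\rho^{-1}\}}\int\zeta(v+g^{-1}B^\kg_{4\rho})^\theta\dd\zeta(v)\dd\mu^n(g)\ll_K e^{-\theta^3n/2}\,|\log\rho|\,\rho^{\theta\alpha}\,\zeta(\kg).
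\]
\end{lemma}

\begin{proof}
We may assume $\zeta\ne0$. Let $\zeta'\in\cM$ be the convolution of $\zeta$ with the uniform probability measure on $B^\kg_{\rho^2}$. Its density is $O_K(\rho^{2(\alpha-d)})$. Using this for $t\le\rho^4$, a sum over dyadic annuli for $\rho^4\le t\le1$, and $\zeta(\kg)\le1$ for $t\ge1$, we get
\[
t^{(d-\alpha)/2}\,\|\zeta'*\gamma_{tI}\|_\infty\ll_K\min\bigl((t/\rho^4)^{(d-\alpha)/2},\,1,\,t^{-\alpha/2}\bigr).
\]
Since $\int p^{1+\theta}\le\|p\|_\infty^\theta\int p$, it follows that $\cE(\zeta')\ll_K|\log\rho|\,\zeta(\kg)$.

Now let $N(g)\le\rho^{-1}$. Then $g\zeta'$ is the convolution of $g\zeta$ with a probability measure on $B^\kg_\rho$. So for $t\in[\rho^2,2\rho^2]$, the density $p=g\zeta'*\gamma_{tI}$ satisfies $p(w)\gg\rho^{-d}g\zeta(B_{5\rho}(w))$. By Fubini's theorem,
\begin{align*}
\int p^{1+\theta}&\gg\rho^{-d(1+\theta)}\int g\zeta(B_\rho(w))\;g\zeta(B_{5\rho}(w))^\theta\dd w\\
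&\gg\rho^{-d\theta}\int g\zeta(B_{4\rho}(gv))^\theta\dd\zeta(v).
\end{align*}
Integrating over these $t$, we find
\[
\cE(g\zeta')\gg\rho^{-\theta\alpha}\int\zeta(v+g^{-1}B^\kg_{4\rho})^\theta\dd\zeta(v).
\]
It remains to apply Theorem \ref{thm:contraction} to $\zeta'$.
\end{proof}

\subsection{Proof of the dimensional increment}

\begin{proof}[Proof of Proposition \ref{pr:increment}]
Put $R=\rho^{2/3}$. Choose a maximal $R$-separated family $(x_i)$ in $\{\inj\ge\rho^{1/2}\}$, and a Borel partition of this set into pieces $U_i\subseteq B_R(x_i)$. The chart $v\mapsto\exp(v)x_i$ is injective and $2$-Lipschitz on $B^\kg_{2R}$, and its image contains $U_i$. Let $\zeta_i$ be the measure on $B^\kg_{2R}$ that corresponds to $\nu|_{U_i}$. The hypothesis on $\nu$ gives $\zeta_i(B_r(v))\ll r^\alpha$ for $r\in[\rho^2,R]$, and $\zeta_i(\kg)\ll R^\alpha$. So Lemma \ref{lem:linear} applies to each $\zeta_i$, with $K\ll1$.

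Let $\eps_0=\lambda\theta^2/4$ and $G_\rho=\{N\le\rho^{-1/4}\}$. For $g\in G_\rho$, define
\[
X_g=\bigcup_i\bigl\{\exp(v)x_i\in U_i\;:\;v\in B^\kg_{2R},\ \zeta_i(v+g^{-1}B^\kg_{4\rho})\le\rho^{\alpha+\eps_0}\bigr\}.
\]
We will show that robustness is witnessed by
\[
\nu'=\int_{G_\rho}g(\nu|_{X_g})\dd\mu^{n_\rho}(g)\le\mu^{n_\rho}*\nu.
\]
Note that $e^{-\theta^3n_\rho/2}\ll\rho^{2\theta\eps_0}$. Apply Markov's inequality in Lemma \ref{lem:linear}, sum over $i$, and use \eqref{eq:tail}. This gives
\begin{equation}\label{eq:loss}
(\mu^{n_\rho}*\nu-\nu')(X)\ll|\log\rho|\,\rho^{\theta\eps_0}+\rho^{s/8}.
\end{equation}

Next fix $y\in X$ and $g\in G_\rho$, and put $V=g^{-1}B_\rho(y)$. This set has diameter at most $2\rho^{3/4}\le R$. By a volume count, it meets $O(1)$ pieces $U_i$. Let $x=\exp(v)x_i$ and $x'=\exp(v')x_i$ be two points of $V\cap U_i$, with $v,v'\in B^\kg_{2R}$. Then $gx'=\exp(z)gx$ for some $z\in B^\kg_{3\rho}$, and $\|g^{-1}z\|\le3\rho^{3/4}\le R$. Since $\inj(x_i)\ge\rho^{1/2}$, the equality $x'=\exp(g^{-1}z)x$ lifts to $\exp(v')=\exp(g^{-1}z)\exp(v)$ in $G$. Hence $v'-v=g^{-1}z+O(R^2)$, and
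\[
\|g(v'-v)\|\le3\rho+O(\rho^{4/3-1/4})<4\rho.
\]
If $V\cap U_i$ meets $X_g$, we may take $x\in X_g$, and conclude that $\nu(V\cap U_i)\le\rho^{\alpha+\eps_0}$. Summing over $i$ gives $\nu(V\cap X_g)\ll\rho^{\alpha+\eps_0}$. Averaging over $g$, we get $\nu'(B_\rho(y))\ll\rho^{\alpha+\eps_0}$. Together with \eqref{eq:loss}, this proves the proposition for all small enough $\eps$.
\end{proof}

\end{document}
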